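\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Heis}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}

\title[Proper affine actions for $3$-manifold groups]{Proper affine actions for graph products and $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated $3$-manifold group acts faithfully and properly discontinuously on some $\RR^n$ by affine transformations with integer coefficients. In particular, all these groups are linear over $\ZZ$. The main case is that of closed graph manifolds with no metric of nonpositive curvature, whose groups are not virtually special. We embed these groups, up to finite index, into graph products of Heisenberg groups, and we show that the existence of proper affine actions passes to graph products. We also deduce that every finitely generated $3$-manifold group is virtually bi-orderable.
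\end{abstract}

\maketitle

\section{Introduction}

A complete affine manifold is a quotient of $\RR^n$ by a group of affine transformations acting freely and properly discontinuously. If the transformations are Euclidean isometries, the group is virtually abelian. In 1977 Milnor \cite{Mi} showed that without this restriction every torsion-free virtually polycyclic group occurs, and he asked whether any other group does. Margulis \cite{Ma} answered with proper actions of nonabelian free groups on $\RR^3$. For a long time the subsequent work concentrated on free groups and on the possible linear parts of their actions; see \cite{Sm} and the survey \cite{DDGS}.

The range of known groups was greatly enlarged by Danciger, Gu\'eritaud and Kassel \cite{DGK1}. They constructed proper affine actions for all right-angled Coxeter groups, hence for all virtually special groups. For later developments, in particular on surface groups, see \cite{BCS,Ca}.

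By work of Agol \cite{Ag}, Wise \cite{Wi}, Liu \cite{Li} and Przytycki--Wise \cite{PW}, the fundamental group of a closed aspherical $3$-manifold is virtually special exactly when the manifold has a Riemannian metric of nonpositive curvature. Thus \cite{DGK1} applies to many $3$-manifold groups, but not to all of them. The serious exceptions are the closed graph manifolds with no such metric, which exist by Leeb \cite{Le}. The same manifolds are the exceptional case for several other questions about $3$-manifold groups, among them linearity over $\ZZ$ and virtual bi-orderability; see \cite{AFW}.

\subsection{New examples of proper affine actions}

A \emph{$3$-manifold group} is the fundamental group of a connected $3$-manifold, possibly noncompact, nonorientable, or with boundary. Our main result is the following.

\begin{theorem}\label{thm:main}
Every finitely generated $3$-manifold group is isomorphic, for some $n$, to a subgroup of $\GL(n,\ZZ)\ltimes\ZZ^n$ acting properly discontinuously on $\RR^n$.
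\end{theorem}

A proper action of a torsion-free group is free, so we obtain:

\begin{corollary}
Every compact aspherical $3$-manifold is homotopy equivalent to a complete affine manifold.
\end{corollary}

Since $\GL(n,\ZZ)\ltimes\ZZ^n$ embeds into $\GL(n+1,\ZZ)$, we also obtain:

\begin{corollary}\label{cor:linear}
Every finitely generated $3$-manifold group is linear over $\ZZ$.
\end{corollary}

The linearity problem for $3$-manifold groups goes back to Thurston \cite[Problem~3.33]{Ki}. Linearity over $\ZZ$ was known for the virtually special and the geometric cases \cite{AFW}. For the remaining graph manifolds there are restrictions on linear representations: Button \cite{Bu} found examples with no faithful representation of dimension four, and Douba \cite{Do} found examples containing a nontrivial element that is virtually unipotent in every representation. The dimension $n$ that we obtain is large, and we make no attempt to optimize it.

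\subsection{An outline: properness from uniform expansion}\label{subsec:outline}

The starting point is the principle of \cite{DGK1}. The derivative of a path of representations $\rho_t:\Gamma\to G$ is a cocycle, and so defines an affine action of $\Gamma$ on the Lie algebra of $G$. This action is proper if the path contracts all large distances at a uniform rate (or, reversing time, expands them). In \cite{DGK1} the path is obtained by varying the off-diagonal entries of the Gram matrix of a reflection group, and distances are measured in a pseudo-Riemannian hyperbolic space.

We keep this principle, and we deform a similar matrix of coupling constants. However, Douba's examples show that we must allow unipotent elements. So we replace the reflections by arbitrary groups that already act properly on an affine space. There is then no invariant quadratic form at our disposal. The role of the distance is played by the logarithm of a single positive matrix coefficient, which we show to be comparable to the norm of the whole matrix.

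Two things must be checked about the rate of change of this logarithm.
\begin{enumerate}
\item It must be large for a short word containing a large letter. For this we convert any proper affine action into an infinitesimal deformation with a positive dominant coefficient (Proposition~\ref{prop:vertex}).
\item It must be large for a long word. The usual ping-pong estimates lose a constant factor at each letter, which is too much for a bound on a derivative. We prove them coefficient by coefficient in the deformation parameter, and recover the derivative by convexity.
\end{enumerate}

\subsection{Proper actions of graph products}

Graph products (Section~\ref{subsec:gp}) interpolate between free products and direct products. Right-angled Coxeter and Artin groups are the graph products of copies of $\ZZ/2\ZZ$ and of $\ZZ$, respectively. The strategy above yields the following.

\begin{theorem}\label{thm:gp}
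Let $G$ be a graph product of finitely many groups, each of which admits a faithful, properly discontinuous affine action on a finite-dimensional real affine space. Then $G$ admits such an action. If the given actions have integer coefficients, then so does the action of $G$.
\end{theorem}

For cyclic vertex groups of order $2$ or $\infty$, this recovers the existence statement of \cite{DGK1}, in a worse dimension. The linear representations in the proof are modelled on those of Tits and Vinberg \cite{Vi}. Related constructions were used by Berlai and de la Nuez Gonz\'alez \cite{BN} to prove linearity of graph products over polynomial rings. Linearity over $\ZZ$ for free products is treated in \cite{DGK2}.

\subsection{Embeddings into graph products}

Let
$$\Heis=\langle x,y,z \mid [x,y]=z,\ [x,z]=[y,z]=1\rangle$$
be the integer Heisenberg group. By a \emph{Sol group} we mean a group $\ZZ^2\rtimes_A\ZZ$ with $A\in\SL(2,\ZZ)$ of trace $>2$. The following substitute for virtual specialness holds without exception.

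\begin{theorem}\label{thm:embed}
Every finitely generated $3$-manifold group has a finite-index subgroup that embeds into a graph product of finitely many Heisenberg groups and Sol groups. For a closed graph manifold, Heisenberg groups suffice.
\end{theorem}

Here graph manifolds are understood not to be covered by torus bundles. Hagen and Przytycki \cite{HP} cubulated graph manifolds cocompactly under the assumption that certain Euler numbers vanish. It is classical that the Euler number of a circle bundle can be absorbed by a homomorphism to $\Heis$. We use this observation inside each Seifert piece, and again in small handles of the neighbouring pieces. The homomorphisms are defined by reading labels on curves, as in Crisp--Wiest \cite{CW}.

Theorem~\ref{thm:embed} also answers a question of Boyer, Rolfsen and Wiest \cite{BRW}.

\begin{corollary}\label{cor:order}
Every finitely generated $3$-manifold group is virtually bi-orderable.
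\end{corollary}

\subsection{Plan of the paper}

Section~\ref{sec:prelim} collects the background and the results that we quote. Section~\ref{sec:criterion} contains the properness criterion and its converse. In Section~\ref{sec:gp} we verify the criterion for graph products, proving Theorem~\ref{thm:gp}. Section~\ref{sec:surface} treats surfaces with boundary. In Section~\ref{sec:manifolds} we glue these to prove Theorem~\ref{thm:embed}, and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:order}. Sections \ref{sec:surface} and~\ref{subsec:graph} are independent of Sections \ref{sec:criterion} and~\ref{sec:gp}.

\section{Notation and reminders}\label{sec:prelim}

For a real vector or matrix $X$, we write $\|X\|$ for the sum of the absolute values of its entries. This norm is submultiplicative. The symbol $\eps$ denotes a formal variable with $\eps^2=0$. A real function on a group \emph{tends to infinity} if each of its sublevel sets is finite.

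\subsection{Properly affine groups}

\begin{definition}
A group is \emph{properly affine} if it has a faithful, properly discontinuous affine action on $\RR^n$ for some $n\geq1$. It is \emph{properly affine over $\ZZ$} if the action can be chosen with values in $\GL(n,\ZZ)\ltimes\ZZ^n$.
\end{definition}

\begin{lemma}\label{lem:easy}
Being properly affine over $\ZZ$ passes to subgroups and to finite-index overgroups. The group $\Heis$ and all Sol groups are properly affine over $\ZZ$.
\end{lemma}

\begin{proof}
The case of subgroups is clear. Suppose $\Gamma'$ has finite index in $\Gamma$ and acts on $\RR^n$. Then $\Gamma$ acts by right translation on the space of $\Gamma'$-equivariant maps $\Gamma\to\RR^n$, which is a product of copies of $\RR^n$ indexed by the cosets. This action has integer coefficients. Evaluation at $1$ is $\Gamma'$-equivariant, so $\Gamma'$ acts faithfully and properly. Elements outside $\Gamma'$ permute the factors nontrivially. Hence $\Gamma$ acts faithfully and properly.

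The group $\Heis$ acts by left multiplication on the space $\RR^3$ of real unipotent upper triangular $3\times3$ matrices. A Sol group acts on $\RR^2\times\RR$ by $(m,k)\cdot(X,h)=(A^kX+m,h+k)$. These actions are affine, integral, free and proper.
\end{proof}

\subsection{Graph products}\label{subsec:gp}

Let $\Lambda$ be a simplicial graph with a group $G_v$ at each vertex $v$. The \emph{graph product} is the quotient of the free product of the $G_v$ by the relations $[G_v,G_w]=1$ for adjacent $v,w$. We write $v\perp w$ if $v$ and $w$ are distinct and not adjacent.

A word $g_m\cdots g_1$ with $g_j\in G_{v_j}\smallsetminus\{1\}$ is \emph{reduced} if, whenever $i<j$ and $v_i=v_j$, there is $l$ with $i<l<j$ and $v_l\perp v_j$.

\begin{fact}[Green \cite{Gr}]
Every element of a graph product is represented by a reduced word, and nonempty reduced words represent nontrivial elements. In particular, the graph product over a full subgraph, or of a family of subgroups of the $G_v$, embeds in the natural way.
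\end{fact}

The following descriptions are immediate from the presentations.
\begin{itemize}
\item The graph product over a disjoint union of graphs is the free product of the graph products over these graphs.
\item The graph product over a tree is the fundamental group of a tree of groups over its barycentric subdivision. The group at a vertex $v$ is $G_v$, the group at the midpoint of an edge $vw$ is $G_v\times G_w$, and the group on the half-edge at $v$ is $G_v$.
\item Adding a vertex with group $\ZZ$ produces an HNN extension. Its stable letter centralizes the subgroup generated by the groups at the adjacent vertices.
\end{itemize}

\subsection{Graphs of groups}\label{subsec:gog}

We use the normal form theorem in the following form.

\begin{fact}[{\cite[\S\,I.5.2]{Se}}]\label{fact:normal}
In a graph of groups, let $(e_1,\dots,e_r)$ be a closed edge path based at $v_0$, with $r\geq1$. Let $g_0,\dots,g_r$ be elements of the successive vertex groups along it. Suppose that $g_i$ lies outside the edge group of $e_i$ whenever $e_{i+1}$ is the reverse of $e_i$. Then the element $g_0e_1g_1\cdots e_rg_r$ of the fundamental group lies outside the vertex group of $v_0$.
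\end{fact}

For a tree of groups, the letters $e_i$ may be omitted.

Suppose a manifold is cut into pieces along a locally finite family of disjoint, connected, two-sided hypersurfaces, each with a basepoint. A based loop is \emph{taut} if it crosses the hypersurfaces only at their basepoints, and as few times as possible in its homotopy class. A \emph{return} is a subpath between two consecutive crossings of the same hypersurface, made in opposite directions. A return of a taut loop is a loop in one piece, and it cannot be homotoped within that piece into the hypersurface: otherwise we could remove two crossings.

\subsection{Three-manifolds}

A \emph{closed graph manifold} is a closed orientable irreducible $3$-manifold whose JSJ decomposition is nontrivial and has only Seifert pieces, and which is not finitely covered by a torus bundle. The next statement combines geometrization with \cite{Ag} and \cite{PW}; see \cite{AFW}.

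\begin{fact}\label{fact:geom}
A closed orientable prime $3$-manifold satisfies one of the following:
\begin{enumerate}
\item its fundamental group has a finite-index subgroup that embeds into a finitely generated right-angled Artin group;
\item it is finitely covered by an oriented circle bundle over a closed oriented surface of positive genus;
\item its fundamental group contains a Sol group with finite index;
\item it is a closed graph manifold.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Lemma~2.1]{KL}}]\label{fact:KL}
A closed graph manifold has a finite cover that is cut by tori into pieces $\Sigma_v\times S^1$, where each $\Sigma_v$ is a compact oriented surface of positive genus with nonempty boundary. In the fundamental group of each of these tori, the fibers of the two adjacent pieces are linearly independent.
\end{fact}

\section{Uniform expansion and properness}\label{sec:criterion}

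\subsection{Actions on Lie algebras}

An infinitesimal deformation of a representation $\rho_0:G\to\GL(N,\RR)$ is a homomorphism $\rho_0+\eps\rho_1:G\to\GL(N,\RR[\eps])$. The map $\gamma\mapsto\rho_1(\gamma)\rho_0(\gamma)^{-1}$ is then a cocycle, and $G$ acts affinely on $\mathfrak{gl}(N,\RR)$ by
\begin{equation}\label{eq:action}
\gamma\bullet Y=\rho_0(\gamma)Y\rho_0(\gamma)^{-1}+\rho_1(\gamma)\rho_0(\gamma)^{-1}.
\end{equation}
Here is the version of the principle of \cite{DGK1} that we need.

\begin{proposition}\label{prop:criterion}
If $\|\rho_1(\gamma)\|/\|\rho_0(\gamma)\|$ tends to infinity, then the action \eqref{eq:action} is properly discontinuous. It is faithful if $\rho_1(\gamma)\neq0$ for all $\gamma\neq1$. It has integer coefficients if $\rho_0$ and $\rho_1$ do.
\end{proposition}

\begin{proof}
If $\gamma\bullet Y=Y'$, then $\rho_1(\gamma)=Y'\rho_0(\gamma)-\rho_0(\gamma)Y$. Hence
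$$\|\rho_1(\gamma)\|\leq(\|Y\|+\|Y'\|)\,\|\rho_0(\gamma)\|,$$
which gives properness. If $\gamma\bullet0=0$ then $\rho_1(\gamma)=0$, which gives faithfulness. The last assertion holds because $\rho_0(\gamma)^{-1}=\rho_0(\gamma^{-1})$.
\end{proof}

\subsection{A converse, with positivity}

Every properly affine group satisfies this criterion, in a way that is detected by one positive matrix coefficient.

\begin{proposition}\label{prop:vertex}
Let $G$ be properly affine. There exist a representation $\pi=\pi_0+\eps\pi_1$ of $G$ over $\RR[\eps]$, a real vector $\xi$, and a real covector $\varphi$ with $\varphi\xi=0$, such that the functions $P,Q$ defined by
$$\varphi\,\pi(g)\,\xi=P(g)+\eps Q(g)$$
have the following properties.
\begin{enumerate}
\item For $g\neq1$ we have $1\leq P(g)\leq Q(g)$.
\item There is $C>0$ such that $\|\pi_0(g)\|\leq CP(g)$ and $\|\pi_1(g)\|\leq CQ(g)$ for all $g\neq1$.
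\item The functions $P$ and $Q/P$ tend to infinity on $G\smallsetminus\{1\}$.
\end{enumerate}
If $G$ is properly affine over $\ZZ$, then $\pi,\xi,\varphi$ may be taken integral.
\end{proposition}

\begin{proof}
Let $G$ act faithfully and properly on $\RR^d$ by $g\cdot X=A_gX+u_g$. Using the Euclidean norm $|\cdot|_2$, set
$$D(g)^2=\min_{X\in\RR^d}\big(|X|_2^2+|g\cdot X|_2^2\big)=u_g^{T}(1+A_gA_g^{T})^{-1}u_g.$$
The second equality is the formula for the solution of least norm of the linear system $X'-A_gX=u_g$. By properness, $D$ tends to infinity.

Only finitely many elements of $G$ have a fixed point in the unit ball. By faithfulness, some rational point therefore has trivial stabilizer. Move the origin to this point, so that $D(g)>0$ for $g\neq1$. Then conjugate by a homothety whose ratio is a large multiple of the denominators of the point. This multiplies $D$ by the ratio, and it restores integrality if the original action was integral. We may thus assume $D(g)\geq1$ for all $g\neq1$.

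\smallskip
\emph{Exterior powers.} Let $E=\bigwedge^*\RR^d$ be the full exterior algebra, with its standard orthonormal basis $(f_i)$. The affine action is a linear action on $\RR^d\oplus\RR f$, with $g f=f+u_g$. On $\bigwedge^*(\RR^d\oplus\RR f)=E\oplus(f\wedge E)$ it induces
$$\widehat\sigma(g)=\begin{pmatrix}\sigma(g)&\beta(g)\\0&\sigma(g)\end{pmatrix},\qquad \sigma(g)={\textstyle\bigwedge^*}A_g,\quad \beta(g)=u_g\wedge\sigma(g)(\cdot).$$
Let $a$ and $b$ be the Hilbert--Schmidt norms of $\sigma(g)$ and $\beta(g)$. For any matrix $B$, the sum of the squares of all minors of $B$, including the empty one, is $\det(1+BB^T)$. Applying this to $A_g$ and to $(A_g\,|\,u_g)$ gives
$$a^2=\det(1+A_gA_g^T),\qquad a^2+b^2=\det(1+A_gA_g^T+u_gu_g^T).$$
Therefore $b=D(g)\,a$. In particular $b\geq a\geq1$ for $g\neq1$.

\smallskip
\emph{Fourth tensor power.} The space of $\widehat\sigma^{\otimes4}$ is a direct sum of copies $E_I$ of $E^{\otimes4}$. The index $I\subset\{1,2,3,4\}$ records which factors lie in $f\wedge E$. The block of $\widehat\sigma(g)^{\otimes4}$ from $E_I$ to $E_J$ vanishes unless $J\subset I$. In that case it is the tensor product of $\beta(g)$ in the positions $I\smallsetminus J$ and $\sigma(g)$ in the other positions. Its Hilbert--Schmidt norm is $a^{4-l}b^l$, where $l=|I\smallsetminus J|$.

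Let $U^-=\bigoplus_{|I|\leq2}E_I$ and $U^+=\bigoplus_{|I|\geq3}E_I$. The subspace $U^-$ is invariant. Write $\widehat\sigma^{\otimes4}=\pi_0+\pi_1$, where $\pi_0$ preserves both $U^-$ and $U^+$, and $\pi_1$ maps $U^+$ to $U^-$ and kills $U^-$. Then $\pi_0+\eps\pi_1$ is a representation. The blocks of $\pi_0$ have $l\leq2$. Hence, for some constant $C$ and all $g\neq1$,
$$\|\pi_0(g)\|\leq Ca^2b^2,\qquad\|\pi_1(g)\|\leq Cb^4.$$

Set $\omega=\sum_{i,j}f_i\otimes f_i\otimes f_j\otimes f_j$. Let $\xi$ be the sum of the copies of $\omega$ in $E_{\{1,2\}}$ and in $E_{\{1,2,3,4\}}$. Let $\varphi$ be the scalar product with the copy of $\omega$ in $E_\varnothing$. Then $\varphi\xi=0$, and
$$P(g)=a^2b^2,\qquad Q(g)=b^4.$$
Thus $P\geq D^2$ and $Q/P=D^2$, and all three properties follow. The construction preserves integrality.
\end{proof}

\section{Uniform expansion for graph products}\label{sec:gp}

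In this section we prove Theorem~\ref{thm:gp}. Let $G$ be the graph product of properly affine groups $G_v$ over a graph with $k$ vertices.

\subsection{Basic setting}

We work over the ring $R=\RR[\tau,\eps]$, where $\tau$ is a polynomial variable. For $a,b\in R$, we write $a\leq b$ if all coefficients of $b-a$ are nonnegative. A vector or matrix over $R$ is a sum $X=\sum_\mu X_\mu\,\mu$ over monomials $\mu$, and we set $|X|=\sum_\mu\|X_\mu\|\,\mu\in R$. Then
$$|X+Y|\leq|X|+|Y|,\qquad|XY|\leq|X|\,|Y|,$$
and $-|a|\leq a\leq|a|$ for $a\in R$.

For each vertex $v$, let $\pi_v,\xi_v,\varphi_v$ be given by Proposition~\ref{prop:vertex}, on a real vector space $U_v$. For $g\in G_v\smallsetminus\{1\}$, put
$$p(g)=\varphi_v\pi_v(g)\xi_v=P(g)+\eps Q(g)\geq1.$$
Fix an integer $C\geq1$ such that, for all $v$ and all $g\in G_v\smallsetminus\{1\}$,
$$|\xi_v|,\ |\varphi_v|\leq C,\qquad|\pi_v(g)|,\ |\pi_v(g)-1|\leq Cp(g).$$
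We set
$$\eta=\frac1{2C^2},\qquad t_0=4C^2,\qquad t=t_0+\tau\in R.$$

\subsection{The representation and its deformations}

Let $U=\bigoplus_vU_v$, $\xi=\sum_v\xi_v$ and $\varphi=\sum_v\varphi_v$. For $g\in G_v$ and $y=(y_w)\in U\otimes R$, define
\begin{equation}\label{eq:rho}
(\rho(g)y)_w=\begin{cases}\pi_v(g)y_v&\text{if }w=v,\\
y_w+t\,\varphi_v\big(\pi_v(g)y_v-y_v\big)\,\xi_w&\text{if }w\perp v,\\
y_w&\text{if $w$ is adjacent to $v$.}\end{cases}
\end{equation}
This is a representation of $G_v$, since the correction terms telescope. Suppose $v$ and $w$ are adjacent. Then $G_v$ does not change $y_w$ and $G_w$ does not change $y_v$. To the other components, these groups add terms depending only on $y_v$ and on $y_w$, respectively. So the two actions commute, and \eqref{eq:rho} defines a representation $\rho:G\to\GL(U\otimes R)$.

For $\gamma\in G$ we study the matrix coefficient
$$F=\varphi\,\rho(\gamma)\,\xi=F_0(\tau)+\eps F_1(\tau).$$

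\subsection{Positivity along reduced words}

Fix a reduced word $\gamma=g_m\cdots g_1$, with $m\geq1$ and $g_j\in G_{v_j}$. Fix also a real vector $y\in U$ with $\|y-\xi\|\leq\eta$. Put
$$y^{(j)}=\rho(g_j\cdots g_1)y,\qquad e_j=\varphi_{v_j}\big(\pi_{v_j}(g_j)-1\big)y^{(j-1)}_{v_j}\in R.$$
Thus the $j$-th letter adds $te_j\xi_w$ to each component $w\perp v_j$. Since $\varphi_w\xi_w=0$, we have
\begin{equation}\label{eq:sum}
\varphi\big(\rho(\gamma)y-y\big)=e_1+\dots+e_m.
\end{equation}
For $y=\xi$, this sum is $F$.

Let $j^-$ be the largest index $i<j$ with $v_i=v_j$, or $0$ if there is none. Let $\mathcal J(j)=\{i\mid j^-<i<j,\ v_i\perp v_j\}$. By \eqref{eq:rho},
$$y^{(j-1)}_{v_j}=A_j\,\xi_{v_j}+Z_j,$$
where
$$\begin{array}{lll}
A_j=1+t\sum_{i\in\mathcal J(j)}e_i,\quad&Z_j=y_{v_j}-\xi_{v_j}\quad&\text{if }j^-=0,\\[4pt]
A_j=t\sum_{i\in\mathcal J(j)}e_i,&Z_j=y^{(j^-)}_{v_j}&\text{if }j^->0.
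\end{array}$$

\begin{lemma}\label{lem:pingpong}
For every $j$ we have $A_j\geq0$ and:
\begin{enumerate}
\item $A_j\geq8C^4e_{j^-}$ if $j^->0$;
\item $\frac12\,p(g_j)A_j\leq e_j\leq\frac32\,p(g_j)A_j$;
\item $|y^{(j)}_{v_j}|\leq4C^2e_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $j$. By (2), the earlier $e_i$ are nonnegative, so $A_j\geq0$.

Suppose $j^->0$. Since the word is reduced, $\mathcal J(j)$ is nonempty; let $l$ be its smallest element. By minimality, $v_l$ does not occur strictly between $j^-$ and $l$. Hence $j^-\in\mathcal J(l)$, and
$$A_j\geq te_l\geq\tfrac12tA_l\geq\tfrac12t^2e_{j^-}\geq8C^4e_{j^-}.$$
This is (1). Together with (3) at the index $j^-$, it gives
\begin{equation}\label{eq:ready}
|Z_j|\leq\eta A_j.
\end{equation}
If $j^-=0$, then \eqref{eq:ready} holds because $|Z_j|\leq\eta$ and $A_j\geq1$.

Write $v=v_j$. We have $e_j=p(g_j)A_j+\varphi_v(\pi_v(g_j)-1)Z_j$. By \eqref{eq:ready},
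$$|\varphi_v(\pi_v(g_j)-1)Z_j|\leq C^2p(g_j)\,\eta A_j=\tfrac12p(g_j)A_j,$$
which proves (2). Finally,
$$|y^{(j)}_v|\leq Cp(g_j)\,(C+\eta)A_j\leq2C^2p(g_j)A_j\leq4C^2e_j.\qedhere$$
\end{proof}

By (1) and (2), if $j^->0$ then
\begin{equation}\label{eq:growth}
A_j\geq4A_{j^-}\qquad\text{and}\qquad e_j\geq4e_{j^-}.
\end{equation}
It follows that
\begin{equation}\label{eq:A}
A_j\geq1,\qquad A_j\geq te_i\quad\text{whenever $i<j$ and $v_i\perp v_j$.}
\end{equation}
Indeed, the first inequality holds at the first occurrence of $v_j$, and the second holds at the first occurrence of $v_j$ after $i$. Both persist by \eqref{eq:growth}. We also see that $F$ has nonnegative coefficients and that $F\geq\frac12p(g_1)$.

\begin{lemma}\label{lem:norm}
Fix $T>0$, and let $\rho_0$ be the real representation obtained by setting $\tau=T$ and $\eps=0$. There is $C'>0$ such that $\|\rho_0(\gamma)\|\leq C'F_0(T)$ for all $\gamma\neq1$.
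\end{lemma}

\begin{proof}
Evaluate everything at $\tau=T$, $\eps=0$. For $y$ as above, let $S(y)\geq0$ be the number \eqref{eq:sum}. Each component of $\rho_0(\gamma)y$ has the form $A\xi_v+Z$, where $0\leq A\leq1+tS(y)$ and $\|Z\|\leq\eta+4C^2S(y)$, by Lemma~\ref{lem:pingpong}. Hence
$$\|\rho_0(\gamma)y\|\leq C''(1+S(y))$$
for some $C''$ independent of $\gamma$ and $y$.

Apply this to $y_\pm=\xi\pm\eta f$, where $f$ is a basis vector of $U$. The left-hand side of \eqref{eq:sum} is linear in $y$, so $S(y_+)+S(y_-)=2F_0(T)$. Therefore $\eta\|\rho_0(\gamma)f\|\leq C''(1+F_0(T))$. We conclude using $F_0(T)\geq\frac12$.
\end{proof}

\subsection{Chains}

From now on, $y=\xi$. A \emph{chain} is a nonempty sequence of indices $c=(j_1<\dots<j_r)$ with $v_{j_i}\perp v_{j_{i+1}}$ for all $i<r$. We write $|c|=r$, and for real $s\geq1$ we set
$$M(s)=\max_c\ s^{|c|}\prod_{j\in c}P(g_j).$$

\begin{lemma}\label{lem:chains}
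\begin{enumerate}
\item For every chain $c$, we have $tF\geq(t/2)^{|c|}\prod_{j\in c}p(g_j)$ in $R$.
\item For every real $T>0$, we have $F_0(T)\leq2k\,M\big(6k(t_0+T)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:pingpong}(2) and \eqref{eq:A}, we have $e_{j_1}\geq\frac12p(g_{j_1})$ and $e_{j_{i+1}}\geq\frac t2\,p(g_{j_{i+1}})\,e_{j_i}$. Moreover $F\geq e_{j_r}$.

(2) Evaluate at $\tau=T$, $\eps=0$. By \eqref{eq:growth}, a sum of distinct $e_i$ belonging to one vertex is at most twice its largest term. So a sum of distinct $e_i$ is always at most $2k$ times its largest term. Lemma~\ref{lem:pingpong}(2) then gives
$$e_j\leq3P(g_j)\,\max\Big(1,\ 2kt\max_{i\in\mathcal J(j)}e_i\Big),$$
where an empty maximum is $0$. By induction on $j$, there is a chain $c$ ending at $j$ with $e_j\leq(6kt)^{|c|}\prod_{i\in c}P(g_i)$. Finally $F_0(T)\leq2k\max_je_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gp}}

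Consider the integers
$$s=6k(t_0+1),\qquad T=2s.$$
Substituting $\tau=T+\eps$ in $\rho$ gives a representation $\rho_0+\eps\rho_1$ over $\RR[\eps]$. It is integral if the vertex data are. We have
$$\varphi\rho_0(\gamma)\xi=F_0(T),\qquad\varphi\rho_1(\gamma)\xi=F_0'(T)+F_1(T).$$
For $\gamma\neq1$ the second quantity is positive, since $F\geq\frac12p(g_1)$. So $\rho_1(\gamma)\neq0$. By Proposition~\ref{prop:criterion} and Lemma~\ref{lem:norm}, it remains to prove the following.

\begin{proposition}
For each $K>0$, only finitely many $\gamma\neq1$ satisfy
\begin{equation}\label{eq:bounded}
F_0'(T)+F_1(T)\leq K\,F_0(T).
\end{equation}
\end{proposition}

\begin{proof}
Suppose \eqref{eq:bounded} holds, and fix a reduced word for $\gamma$. Both terms on the left are nonnegative.

Since $F_0$ has nonnegative coefficients, the function $u\mapsto\log F_0(\mathrm e^u)$ is convex. Its derivative at $u=\log T$ is at most $TK$. Hence $F_0(T)\leq T^{TK}F_0(1)$. By Lemma~\ref{lem:chains}(2),
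\begin{equation}\label{eq:upper}
F_1(T)\leq KF_0(T)\leq2kKT^{TK}M(s).
\end{equation}

Let $c$ be a chain realizing $M(s)$. In Lemma~\ref{lem:chains}(1), set $\tau=T$ and compare the coefficients of $\eps$. Since $(t_0+T)/2\geq s$, we get
\begin{equation}\label{eq:lower}
(t_0+T)\,F_1(T)\geq M(s)\sum_{j\in c}\frac{Q(g_j)}{P(g_j)}.
\end{equation}
By \eqref{eq:upper} and \eqref{eq:lower}, the last sum is bounded independently of $\gamma$. Each of its terms is at least $1$, and $Q/P$ tends to infinity on each vertex group. So $|c|$ is bounded, and the letters $g_j$ with $j\in c$ lie in a fixed finite set. Therefore $M(s)$ is bounded independently of $\gamma$.

This bound applies to all chains. Every single index is a chain and $P$ tends to infinity, so all letters of the word lie in a fixed finite set. The lengths of chains are bounded too, since $s>1$ and $P\geq1$. If a vertex occurs $l$ times in a reduced word, then there is a chain of length $2l-1$. So the length of the word is bounded, and $\gamma$ lies in a fixed finite set.
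\end{proof}

\section{Surfaces with Heisenberg boundary}\label{sec:surface}

Let $\Sigma$ be a compact connected oriented surface of genus $g$, with boundary components $\partial_1,\dots,\partial_k$ and basepoints $b_j\in\partial_j$. We assume
\begin{equation}\label{eq:genus}
k\geq1\qquad\text{and}\qquad2g+2\geq10k.
\end{equation}
For $1\leq j\leq k$, define subsets of $\ZZ/(2g+2)\ZZ$ by
$$I_j=\{10j-9,\dots,10j-6\},\qquad I_j'=\{10j-4,\dots,10j-1\}.$$
These $2k$ intervals are pairwise disjoint, and no two of them are adjacent.

Let $\cP_\Sigma$ be the graph product of infinite cyclic groups $\langle s_i\rangle$, for $i\in\ZZ/(2g+2)\ZZ$, and of copies $H_j=\langle x_j,y_j,z_j\rangle$ and $H_j'=\langle x_j',y_j',z_j'\rangle$ of $\Heis$, for $1\leq j\leq k$. The edges of the graph join:
\begin{itemize}
\item $s_i$ to $s_{i+1}$;
\item $H_j$ to $H_j'$;
\item $H_j$ to $s_i$ for $i\in I_j$, and $H_j'$ to $s_i$ for $i\in I_j'$.
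\end{itemize}

\begin{proposition}\label{prop:surface}
Let $\alpha_1,\dots,\alpha_k$ be nonzero integers. There is a multiplicative map $\theta$ from the homotopy classes of paths in $\Sigma$ with endpoints in $\{b_1,\dots,b_k\}$ to $\cP_\Sigma$ such that, for every $j$:
\begin{enumerate}
\item $\theta(\partial_j)=(z_jz_j')^{\alpha_j}$;
\item if $\gamma\in\pi_1(\Sigma,b_j)$ and $\theta(\gamma)\in H_j\times H_j'$, then $\gamma$ is a power of $\partial_j$.
\end{enumerate}
\end{proposition}

The reason for using two Heisenberg groups at each boundary component is that the products $zz'$ attached to the edges of a tree generate a free group, as in \cite{BB}.

\subsection{A model for $\Sigma$}

Let $\Delta\subset\HH^2$ be a right-angled $(2g+2)$-gon. Let $W$ be the group generated by the reflections $\bar s_i$ in its sides, and for a set of indices $I$ let $W_I=\langle\bar s_i\mid i\in I\rangle$. We call the polygons $w\Delta$, for $w\in W$, \emph{tiles}.

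Send $\bar s_i$ to one of the two standard generators of $(\ZZ/2\ZZ)^2$, according to the parity of $i$. The kernel $B$ of this homomorphism is torsion-free and preserves the orientation. The surface $\overline\Sigma=B\backslash\HH^2$ is made of four tiles and has Euler characteristic $4-(2g+2)$, so it has genus $g$. The preimage of the $i$-th side of $\Delta$ in $\overline\Sigma$ is a simple closed curve $c_i$. Consecutive curves $c_i,c_{i+1}$ cross at a single point $q_i$, and there are no other intersections.

For each $j$ we choose three closed discs in $\Delta$:
\begin{itemize}
\item a thin neighbourhood $T_j$ of the union of the sides $10j-8$ and $10j-7$;
\item a thin neighbourhood $T_j'$ of the union of the sides $10j-3$ and $10j-2$;
\item a band $D_j$ in the interior of $\Delta$, joining $T_j$ to $T_j'$ and meeting each of them in one boundary arc.
\end{itemize}
The disc $T_j$ meets exactly the sides with indices in $I_j$, and $T_j'$ exactly those with indices in $I_j'$. We make the sets $N_j=T_j\cup D_j\cup T_j'$ pairwise disjoint. The preimage of $T_j$ in $\overline\Sigma$ is a regular neighbourhood of two curves crossing once, that is, a one-holed torus. It is $\pi_1$-injective since $g\geq2$. The same holds for $T_j'$.

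We identify $\Delta$ with one of the four tiles of $\overline\Sigma$. In this tile only, we remove a small open disc from the interior of each $D_j$. We identify the resulting surface with $\Sigma$, so that the hole in $D_j$ has boundary $\partial_j$.

\subsection{Reading labels}

Draw an arc from $\partial_j$ to $q_{10j-8}$ in $D_j\cup T_j$, and an arc from $\partial_j$ to $q_{10j-3}$ in $D_j\cup T_j'$. We take these arcs disjoint, avoiding $b_j$, and with interiors in the interior of $\Delta$. Label them $z_j^{\alpha_j}$ and $z_j'^{\,\alpha_j}$, and co-orient them so that $\partial_j$ crosses both positively.

Label the curve $c_i$ by $s_i$, except for the following curves:
$$\begin{array}{c|cccc}
\text{curve}&c_{10j-8}&c_{10j-7}&c_{10j-3}&c_{10j-2}\\\hline
\text{label}&s_{10j-8}\,x_j^{\alpha_j}&s_{10j-7}\,y_j&s_{10j-3}\,x_j'^{\,\alpha_j}&s_{10j-2}\,y_j'.
\end{array}$$
Co-orient all the curves. For a path transverse to this labelled graph, let $\theta$ be the product of the labels crossed, in order, with exponent $\pm1$ according to the co-orientation.

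To see that $\theta$ is invariant under homotopy, we check that a small loop around each $q_i$ reads $1$. Around $q_{10j-8}$, all labels lie in the direct product $\langle s_{10j-8},s_{10j-7}\rangle\times H_j$. The two curves contribute a commutator equal to $z_j^{\pm\alpha_j}$, whose sign changes when we reverse the co-orientation of $c_{10j-8}$. We choose this co-orientation so that the commutator cancels the central label of the arc. We do the same at $q_{10j-3}$. At every other $q_i$ the labels of the two curves commute, by the definition of $I_j$ and $I_j'$.

Thus $\theta$ is well defined on homotopy classes of paths with endpoints off the labelled graph. Property (1) of Proposition~\ref{prop:surface} holds by construction.

\subsection{Proof of Proposition~\ref{prop:surface}(2)}

Let $\overline\cP$ be the quotient of $\cP_\Sigma$ by the relations $s_i^2=1$. It suffices to prove (2) for the composite map to $\overline\cP$, which we still denote by $\theta$. Killing the Heisenberg groups gives a retraction $\overline\cP\to W$; let $\cK$ be its kernel.

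\smallskip
\emph{The kernel.} Let $\Xi$ be the graph whose vertices are the cosets $wW_{I_j}$ and $wW_{I_j'}$, with an edge between $wW_{I_j}$ and $wW_{I_j'}$ for all $w\in W$ and all $j$. To the vertex $X=wW_{I_j}$ attach the group $H_X=wH_jw^{-1}$, and similarly for $wW_{I_j'}$. Then $\cK$ is the graph product of the $H_X$ over $\Xi$. Indeed, $W$ acts on this graph product by permuting the factors, with $W_{I_j}$ acting trivially on $H_j$ and $W_{I_j'}$ on $H_j'$, and the semidirect product has the same presentation as $\overline\cP$.

Since $W_{I_j\cup I_j'}=W_{I_j}*W_{I_j'}$, each component of $\Xi$ is a copy of the Bass--Serre tree of one of these free products.

\smallskip
\emph{The lifted picture.} Let $\widetilde\Sigma\subset\HH^2$ be the preimage of $\Sigma$. For a path $\gamma$ in $\widetilde\Sigma$ from the tile $w\Delta$ to the tile $w'\Delta$, the image of $\theta(\gamma)$ in $W$ is $w^{-1}w'$. So
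$$\widetilde\theta(\gamma):=w\,\theta(\gamma)\,w'^{-1}$$
lies in $\cK$, and $\widetilde\theta$ is multiplicative. A crossing whose label has no Heisenberg letter contributes $1$. A crossing made from the tile $w\Delta$, with Heisenberg letter $h$, contributes $wh^{\pm1}w^{-1}$.

The components of $W\cdot T_j$ correspond bijectively to the cosets $wW_{I_j}$, and those of $W\cdot T_j'$ to the cosets $wW_{I_j'}$. We call these components \emph{handles}. They are simply connected, being lifts of $\pi_1$-injective subsurfaces, and they contain no holes. The band $wD_j$ joins the handles $wW_{I_j}$ and $wW_{I_j'}$. So handles and bands correspond to the vertices and edges of $\Xi$.

Consequently each component $\widehat V$ of $W\cdot N_j$ is a tree of handles and bands. It is simply connected and noncompact, so its boundary consists of properly embedded lines. Let $V=\widehat V\cap\widetilde\Sigma$, and let $\cK_V$ be the graph product over the corresponding component of $\Xi$. Then $\cK$ is the free product of the groups $\cK_V$. The map $\widetilde\theta$ sends:
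\begin{itemize}
\item paths in the handle $X$ into $H_X$;
\item paths in the band joining $X$ to $X'$ into $H_X\times H_{X'}$;
\item paths that avoid the interiors of all the $V$ to $1$.
\end{itemize}
Below, all basepoints are chosen off the labelled graph.

\smallskip
\emph{Step 1: loops in $V$.} We claim that if a loop $\gamma$ in $V$ is based in the band joining $X$ to $X'$, and $\widetilde\theta(\gamma)\in H_X\times H_{X'}$, then $\gamma$ is homotopic into this band.

Cut $V$ along the arcs separating bands from handles, and take $\gamma$ taut. There is no return in a handle, or in a band without a hole, since these are simply connected. A return in a band with a hole winds around the hole $l\neq0$ times. If the band joins $Y$ to $Y'$, its value is $(z_Yz_{Y'})^{\pm l\alpha_j}$, where $z_Y,z_{Y'}$ generate the centers of $H_Y,H_{Y'}$. This element lies in neither $H_Y$ nor $H_{Y'}$.

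Now $\cK_V$ is the fundamental group of a tree of groups as in Section~\ref{subsec:gp}, and this tree is dual to our decomposition of $V$. By Fact~\ref{fact:normal}, if $\gamma$ made any crossing then $\widetilde\theta(\gamma)$ would lie outside $H_X\times H_{X'}$. This proves the claim.

Nontrivial loops in a band have nontrivial value. Hence every homotopically nontrivial loop in $V$ has nontrivial value, wherever it is based.

\smallskip
\emph{Step 2: loops in $\widetilde\Sigma$.} We claim that if a loop $\gamma$ in $\widetilde\Sigma$ is based in $V$, and $\widetilde\theta(\gamma)\in\cK_V$, then $\gamma$ is homotopic into $V$.

Cut $\widetilde\Sigma$ along the boundary lines of all the $\widehat V$. Each line separates $\HH^2$, so the dual graph is a tree. The complementary pieces are simply connected and contain no holes. View $\cK$ as the fundamental group of a tree of groups over this tree, with the groups $\cK_V$ at the corresponding vertices and trivial groups everywhere else.

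Take $\gamma$ taut. It has no return in a complementary piece, and by Step~1 its other returns have nontrivial values. The claim follows from Fact~\ref{fact:normal}.

\smallskip
\emph{Conclusion.} Let $\gamma\in\pi_1(\Sigma,b_j)$ with $\theta(\gamma)\in H_j\times H_j'$. The image of $\theta(\gamma)$ in $W$ is trivial. So the lift of $\gamma$ starting in the tile $\Delta$ ends in $\Delta$, and is a loop in $\widetilde\Sigma$ with value $\theta(\gamma)$. By Step~2 and then Step~1, it is homotopic into the holed band $D_j$. Therefore $\gamma$ is a power of $\partial_j$.\qed

\section{Three-manifold groups}\label{sec:manifolds}

\subsection{Graph manifolds}\label{subsec:graph}

We first improve the cover of Fact~\ref{fact:KL}, by a standard gluing argument \cite{He}.

\begin{lemma}\label{lem:cover}
In Fact~\ref{fact:KL} we may assume that every $\Sigma_v$ satisfies \eqref{eq:genus}, and that the graph dual to the decomposition is simplicial and has no triangles.
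\end{lemma}

\begin{proof}
Suppose $\Sigma_v$ has genus $g\geq1$ and $k$ boundary components, and write
$$\pi_1\Sigma_v=\Big\langle a_i,b_i,\partial_j\ \Big|\ \prod_i[a_i,b_i]=\prod_j\partial_j\Big\rangle.$$
Map this group to the Heisenberg group modulo $11$ by $a_1\mapsto x^k$, $b_1\mapsto y$ and $\partial_j\mapsto z$, killing the other generators. The kernel defines a cover $\Sigma_v'$, of some degree $d$, in which every boundary component has degree $11$. Its genus $g'$ and its number $k'$ of boundary components satisfy
$$2g'-2+k'=d(2g-2+k)\geq dk=11k'.$$
So $\Sigma_v'$ satisfies \eqref{eq:genus}.

Take the product of $\Sigma_v'$ with the $11$-fold cover of $S^1$. Over a boundary torus $T$, each boundary component of this product is the cover corresponding to the subgroup $11\,\pi_1T$. Take enough copies of these products to have the same total degree over all pieces. Their boundary tori can then be matched, and a component of the result is a finite cover of the manifold. Fibers of adjacent pieces remain independent.

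Finally, free groups are residually finite, so the dual graph has a finite cover with no cycles of length at most $3$. Pulling back this cover does not change the pieces.
\end{proof}

\begin{proposition}\label{prop:graph}
The fundamental group of a closed graph manifold has a finite-index subgroup that embeds into a graph product of finitely many copies of $\Heis$.
\end{proposition}

\begin{proof}
Let $M$ be a cover as in Lemma~\ref{lem:cover}, with pieces $M_v=\Sigma_v\times S^1$ and fibers $f_v$. For each edge $e=vw$ of the dual graph, let $T_e$ be the corresponding torus, with a basepoint $b_e$. Let $\partial_{e,v}\in\pi_1T_e$ be the class of the boundary component of $\Sigma_v$, so that $(\partial_{e,v},f_v)$ is a basis of $\pi_1T_e$.

Let $N\geq1$ be a common multiple of the indices $[\pi_1T_e:\langle f_v,f_w\rangle]$. For $e=vw$, there is then a homomorphism $\lambda_{e,v}:\pi_1T_e\to\ZZ$ with
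$$\lambda_{e,v}(f_v)=N,\qquad\lambda_{e,v}(f_w)=0.$$
The pair $(\lambda_{e,v},\lambda_{e,w})$ is injective, and $\lambda_{e,w}(\partial_{e,v})\neq0$.

\smallskip
\emph{The target.} To each vertex $v$ attach two copies $H_v,H_v'$ of $\Heis$, with central generators $z_v,z_v'$. The boundary components of $\Sigma_v$ correspond bijectively to the neighbours $w$ of $v$. Let $\cP_v$ be the group $\cP_{\Sigma_v}$ of Section~\ref{sec:surface}, formed with new generators $s_{v,i}$ and with the groups $H_w,H_w'$ of these neighbours. Let $\Lambda_v$ be its defining graph.

Form the union of the graphs $\Lambda_v$, and for each $v$ join $H_v$ and $H_v'$ to all vertices of $\Lambda_v$. Let $\cP^\circ$ be the resulting graph product. Since the dual graph has no triangles, $\Lambda_v$ is a full subgraph. So $\cP^\circ$ contains $\cP_v\times H_v\times H_v'$. For $e=vw$, this subgroup contains
$$E_e=H_v\times H_v'\times H_w\times H_w'.$$
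Finally, for each $e$ add an infinite cyclic vertex group $\langle t_e\rangle$, joined to the four factors of $E_e$. The resulting graph product $\cP$ is a multiple HNN extension of $\cP^\circ$, in which $t_e$ centralizes $E_e$. Since $\ZZ\subset\Heis$, it suffices to embed $\pi_1M$ into $\cP$.

\smallskip
\emph{The map on a piece.} Consider paths in $M_v$ with endpoints among the $b_e$. Let $\theta_v$ be the projection to $\Sigma_v$ followed by the map of Proposition~\ref{prop:surface}, with exponents $\lambda_{e,w}(\partial_{e,v})$. On $\pi_1T_e$, the map $\theta_v$ is $\gamma\mapsto(z_wz_w')^{\lambda_{e,w}(\gamma)}$.

There is also a multiplicative map $\chi_v$ from these paths to $\Heis$ whose restriction to each $\pi_1T_e$ is $\gamma\mapsto z^{\lambda_{e,v}(\gamma)}$. To define it, use the presentation of $\pi_1\Sigma_v$ from Lemma~\ref{lem:cover}, and set
$$f_v\mapsto z^N,\qquad\partial_{e,v}\mapsto z^{\lambda_{e,v}(\partial_{e,v})},\qquad a_1\mapsto x^{l},\qquad b_1\mapsto y,$$
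where $l=\sum_e\lambda_{e,v}(\partial_{e,v})$. Send the other generators, and the paths joining the basepoint of the presentation to the $b_e$, to $1$.

Define
$$\Theta_v=(\theta_v,\chi_v,\chi_v)\quad\text{with values in }\cP_v\times H_v\times H_v'.$$
For $e=vw$, both $\Theta_v$ and $\Theta_w$ restrict on $\pi_1T_e$ to the injective homomorphism
\begin{equation}\label{eq:torus}
\gamma\longmapsto(z_vz_v')^{\lambda_{e,v}(\gamma)}\,(z_wz_w')^{\lambda_{e,w}(\gamma)}\in E_e.
\end{equation}
Moreover, by Proposition~\ref{prop:surface}(2),
\begin{equation}\label{eq:preimage}
\gamma\in\pi_1(M_v,b_e)\text{ and }\Theta_v(\gamma)\in E_e\quad\Longrightarrow\quad\gamma\in\pi_1T_e.
\end{equation}

\smallskip
\emph{Gluing.} Co-orient the tori. Along a loop in $M$, read $\Theta_v$ on each subpath in $M_v$, and $t_e^{\pm1}$ at each crossing of $T_e$. Since $t_e$ commutes with the image of \eqref{eq:torus}, van Kampen's theorem shows that this defines a homomorphism $\Theta:\pi_1M\to\cP$. We take as basepoint some $b_{e_0}$, regarded as a point of one adjacent piece.

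Let $\gamma$ be a taut loop with $\Theta(\gamma)=1$. By \eqref{eq:preimage}, each return of $\gamma$ to a torus $T_e$ has value outside $E_e$. Apply Fact~\ref{fact:normal} to the HNN extension $\cP$ of $\cP^\circ$: it shows that $\gamma$ makes no crossing. So $\gamma$ lies in one piece. By \eqref{eq:preimage} it belongs to $\pi_1T_{e_0}$, and by the injectivity of \eqref{eq:torus} it is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:embed}}

Call a group \emph{admissible} if it embeds into a graph product of finitely many Heisenberg groups and Sol groups. Subgroups, finite free products and finite direct products of admissible groups are admissible. So are finitely generated right-angled Artin groups. So are the fundamental groups of closed orientable surfaces, which embed into right-angled Artin groups \cite{CW}.

Let $\Gamma$ be a finitely generated $3$-manifold group. By Scott's core theorem \cite{Sc}, it is the fundamental group of a compact $3$-manifold. After passing to a subgroup of index at most $2$, we may assume this manifold orientable. A manifold with boundary is a retract of its double, so we may also assume it closed. By the prime decomposition, $\Gamma=\Gamma_1*\dots*\Gamma_r$, where each $\Gamma_i$ is the fundamental group of a closed orientable prime manifold.

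Each $\Gamma_i$ is virtually admissible. This is clear in cases (1) and (3) of Fact~\ref{fact:geom}, and case (4) is Proposition~\ref{prop:graph}. In case (2), the circle bundle over the surface $S$ has fundamental group
$$\Big\langle a_i,b_i,f\ \Big|\ f\text{ central},\ \prod_i[a_i,b_i]=f^l\Big\rangle$$
for some $l\in\ZZ$. Map it to $\Heis$ by $a_1\mapsto x^l$, $b_1\mapsto y$ and $f\mapsto z$, killing the other generators. Together with the projection to $\pi_1S$, this embeds the group into $\pi_1S\times\Heis$.

Choose admissible normal subgroups $\Gamma_i'$ of finite index in $\Gamma_i$. The kernel of $\Gamma\to\prod_i\Gamma_i/\Gamma_i'$ has finite index. By the Kurosh subgroup theorem, it is a free product of a finitely generated free group and finitely many conjugates of the $\Gamma_i'$. It is therefore admissible. The last assertion of the theorem is Proposition~\ref{prop:graph}.\qed

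\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:order}}

By Lemma~\ref{lem:easy} and Theorem~\ref{thm:gp}, admissible groups and their finite-index overgroups are properly affine over $\ZZ$. Theorem~\ref{thm:main} now follows from Theorem~\ref{thm:embed}.

The group $\Heis$ is torsion-free nilpotent, hence bi-orderable. A Sol group $\ZZ^2\rtimes_A\ZZ$ is bi-orderable as well. Indeed, an eigenvector of $A^T$ has irrational slope and positive eigenvalue, so it defines an $A$-invariant order on $\ZZ^2$, which we extend lexicographically. Graph products of bi-orderable groups are bi-orderable, by a theorem of Chiswell \cite{Ch}. So admissible groups are bi-orderable, and Corollary~\ref{cor:order} follows from Theorem~\ref{thm:embed}.\qed

\end{document}
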